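# Optimal Matrix-Vector Complexity of Semidefinite Programming via Random Quasi-Newton Updates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Semidefinite programs (SDPs) are widely used in machine learning, and scalable solvers access their data through matrix-vector products. Yet the known methods with logarithmic dependence on the accuracy use as many products as reading the whole input. In this paper, we determine the number of products needed, up to logarithmic factors. First, for $m$ constraints on $n\times n$ matrices, we give a randomized algorithm that uses $\tilde O(m+n)$ products, and we show that $\Omega(m+n)$ are necessary. Second, the algorithm removes the matrix factorization from each iteration of the cutting plane method. On an input with $\mathrm{nnz}$ nonzero entries, it takes $\tilde O(m\cdot\mathrm{nnz}+m^3+n^3)$ operations without fast matrix multiplication. It also handles an additional convex constraint given by a separation oracle. Our method builds on the scaled random directions that Lin, Ye and Zhang used for the BFGS update.

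**Keywords:** semidefinite programming, quasi-Newton methods, matrix-vector complexity, cutting plane methods, randomized algorithms

## 1. Introduction

Metric learning, sparse PCA, experimental design and many other problems lead to a semidefinite program

$$\mathrm{OPT}=\min\{\langle C,X\rangle:\ \mathcal A(X)=b,\ X\succeq0,\ \operatorname{tr}X\le1\}.\tag{1}$$

Here $C,A_1,\dots,A_m$ are symmetric $n\times n$ matrices, $\mathcal A(X)=(\langle A_j,X\rangle)_{j\le m}$, and the adjoint is $\mathcal A^*(y)=\sum_jy_jA_j$. We assume that (1) is feasible and that $\|C\|_F,\|A_j\|_F\le1$. Any feasible SDP with a known trace bound can be scaled to this form.

First-order methods (Helmberg and Rendl, 2000; Arora and Kale, 2007; Yurtsever et al., 2021) need only the three operations

$$v\mapsto Cv,\qquad (y,v)\mapsto\mathcal A^*(y)v,\qquad u\mapsto\mathcal A(uu^\top).\tag{2}$$

We call each of them a *product*. Products are cheap for sparse or structured data, but the general guarantees of these methods are polynomial in the inverse accuracy $1/\epsilon$.

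Cutting plane methods (Lee et al., 2015; Jiang et al., 2020b) and interior point methods (Jiang et al., 2020a; Huang et al., 2022; Song and Zhang, 2026) depend only logarithmically on $1/\epsilon$. However, a cutting plane method solves a new eigenvalue problem in each of its $\tilde O(m)$ iterations, and one such problem can require $\Omega(n)$ products (Braverman et al., 2020). To our knowledge, no high-accuracy method improves on the $O(n\min\{m,n\})$ products that recover all the data. This leaves a quadratic gap when $m=n$: *how many products are needed to solve an SDP to high accuracy?*

The same difficulty appears in running times. Jiang et al. (2020a) name the inversion of the slack matrix in every iteration as a barrier to faster solvers. Huang et al. (2022) ask whether SDPs can be solved as fast as linear systems, and they achieve this for $m=\Omega(n^2)$. For smaller $m$, a basic question remains: *can the factorization in each iteration be avoided?*

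We answer both questions. Our tool comes from Lin et al. (2022). They showed that BFGS updates approximate a fixed matrix at a rate free of its condition number, provided that the random directions are scaled by a factor of the current inverse approximation. We use such directions to approximate a slack matrix that is indefinite and changes at every step. Our contributions are as follows.

- First, we solve (1) with $\tilde O(m+n)$ products (Theorem 9). For $2\le m\le\binom{n-1}2$ and inverse polynomial accuracy, every randomized algorithm needs $\Omega(m+n)$ products (Theorem 11).
- Second, the algorithm takes $\tilde O(m\cdot\mathrm{nnz}+m^3+n^3)$ operations with classical matrix multiplication. When $\mathrm{nnz}=O(m^2+n^2)$, this is the cost of Gaussian elimination on matrices of orders $m$ and $n$, up to logarithmic factors.
- Third, we allow an additional convex constraint given only by a separation oracle. The algorithm then makes $\tilde O(m)$ oracle calls and still uses $\tilde O(m+n)$ products (Corollary 10).

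| Method | Products | Operations with classical multiplication |
|---|---|---|
| Cutting plane (Lee et al., 2015) | $mn$ | $m(\mathrm{nnz}+m^2+n^3)$ |
| Log-barrier interior point (Jiang et al., 2020a) | $n\min\{m,n\}$ | $\sqrt n(m^3+n^3)$, plus Hessian assembly |
| This paper (Theorem 9) | $m+n$ | $m\cdot\mathrm{nnz}+m^3+n^3$ |
| Lower bound (Theorem 11) | $m+n$ | |

*Table 1: High-accuracy SDP solvers, with logarithmic factors omitted. Our upper bounds hold in expectation. Section 5 treats fast matrix multiplication.*

### 1.1 Other Related Work

Gower and Richtárik (2017) proposed adaptively scaled sketches for randomized BFGS, and Rodomanov and Nesterov (2021) proved explicit rates for greedy updates. The trace and log-determinant measure that we use is due to Byrd and Nocedal (1989). Dunagan and Harvey (2007) solve linear systems by either making progress or improving a preconditioner. Vladu (2023) carried this idea to interior point methods, but each barrier gradient there still inverts the slack matrix.

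Our determinant count for a list of stored directions adapts the argument of Atkinson and Vaidya (1995). The spectral bundle method of Helmberg and Rendl (2000) also combines an aggregate matrix with low-rank pieces. Our direction search is a variant of randomized block iteration (Halko et al., 2011; Musco and Musco, 2015). Our lower bound uses the Wishart technique of Braverman et al. (2020), to whom the $\Omega(n)$ part is essentially due.

Section 2 gives preliminaries. Section 3 presents the algorithm and its rates, and Section 4 states the lower bound. Section 5 compares our bounds with earlier ones, and Section 6 concludes. All proofs are in the appendices.

## 2. Preliminaries

We write $\|\cdot\|$ for the Euclidean or spectral norm, and $\langle\cdot,\cdot\rangle$ for the trace inner product. Throughout, $n\ge2$, $\epsilon\in(0,1/2]$ and $\ell=\ln(mn/\epsilon)$. The notation $\tilde O$ hides powers of $\ell$, and $O^*$ also hides $n^{o(1)}$. We count exact real operations, including square roots and Gaussian samples. The cost of multiplying an $n\times n$ matrix by an $n\times k$ matrix is $\mathsf M(n,k)$, and $\omega$ is the exponent of square matrix multiplication.

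For $z\in\mathbb R^m$, put $\phi(z)=b^\top z+\min\{0,\lambda_{\min}(C-\mathcal A^*(z))\}$. Weak duality gives $\phi(z)\le\mathrm{OPT}$.

**Definition 1 ($\epsilon$-solution).** A pair $(X,z)$ is an $\epsilon$-solution of (1) if
$$X\succeq0,\qquad \operatorname{tr}X\le1,\qquad \|\mathcal A(X)-b\|_\infty\le\epsilon,\qquad \langle C,X\rangle\le\phi(z)+\epsilon .$$

We will reduce (1) to the following problem.

**Definition 2 (Homogeneous feasibility).** We are given symmetric matrices with $\sum_j\|A_j\|_F^2\le1$, and a *cut oracle*. At a point $y$, the oracle either accepts or returns a vector $g$ with $\|g\|\le1$ and $g^\top y\le0$. The task is to output one of the following:

- **(D)** an accepted point $y$ with $\mathcal A^*(y)\succ0$;
- **(P)** a matrix $X\succeq0$ and weights $\lambda_i\ge0$ on returned cuts $g_i$, with $\operatorname{tr}X+\sum_i\lambda_i=1$ and $\|\mathcal A(X)+\sum_i\lambda_ig_i\|\le\epsilon$.

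### 2.1 Notation for Convergence Analysis

It is convenient to treat cuts as extra diagonal entries. When the oracle returns $g$, we enlarge each $A_j$ by one diagonal entry $g_j$ and pad all other matrices with zeros. The new coordinate vector $u$ then satisfies $\mathcal A(uu^\top)=g$.

The matrices held by the algorithm have the form $X=\operatorname{diag}(X^\circ,\lambda_1,\lambda_2,\dots)$, where $X^\circ$ is the leading $n\times n$ block. The symbol $S$ always denotes the original $n\times n$ matrix $\mathcal A^*(y)$. The normalization in Definition 2 gives

$$\|S\|\le\|y\|,\qquad\|\mathcal A(X)\|\le\|X^\circ\|_F+\textstyle\sum_i\lambda_i\le\operatorname{tr}X\quad\text{for }X\succeq0.\tag{3}$$

We fix the parameters

$$k=\max\Big\{1,\Big\lfloor\frac n{2m}\Big\rfloor\Big\},\qquad w=10k,\qquad\Lambda=\Big(\frac{10^3mn}{\epsilon}\Big)^2,\qquad\rho=\Lambda^{-4}.\tag{4}$$

They satisfy $2k\le n$, $n/k\le4m$, $mk\le m+n$ and $\ln\Lambda\le\sqrt\Lambda/50$.

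### 2.2 Random Quasi-Newton Updates

To approximate a fixed matrix $S\succ0$, Lin et al. (2022) keep a square factor $L$ of the current inverse approximation $L^\top L$. They update along $L^\top z$ for an isotropic random vector $z$. The progress then depends only on
$$M=LSL^\top,$$
so the condition number of $S$ plays no role. We use the same scaling with blocks of $k$ directions. The next statement is a block counterpart of their factor update, and it is proved in Appendix A.

**Proposition 3.** Let $L$ and $L^{-1}$ be given. Suppose $U$ has at most $k$ columns, has full column rank, and satisfies $L^\top L\pm UU^\top\succ0$. Then a square factor $L_+$ with $L_+^\top L_+=L^\top L\pm UU^\top$ can be computed, together with $L_+^{-1}$, in $O(n^2k)$ or $O^*(\mathsf M(n,k))$ operations.

## 3. Rates of Random Quasi-Newton Methods for Semidefinite Programs

We begin with a fixed symmetric matrix. We then solve the homogeneous problem, where the matrix moves. Finally, we turn to general programs.

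### 3.1 A Fixed Symmetric Matrix

Deciding whether $M\succ0$ may take $\Omega(n)$ products. With far fewer products, we can find either a nearly nonpositive direction or $k$ directions along which $M$ is far from the identity.

**Lemma 4.** Let $M$ be symmetric but not positive definite, and let $\delta\in(0,1)$. Put $E=M-I$, $\Gamma=3n^4$ and $q=\lceil2\ln(2\Gamma^2/\delta)\rceil$. Let $\Omega\in\mathbb R^{n\times2k}$ have independent standard Gaussian entries. With probability at least $1-1/n$, the range $\mathcal V$ of $[E^q\Omega,\ E^{q+1}\Omega]$ contains one of the following:

- **(a)** a $k$-dimensional subspace on which $z^\top Mz<\frac12\|z\|^2$ for $z\neq0$;
- **(b)** a $k$-dimensional subspace on which $z^\top Mz>\frac32\|z\|^2$ for $z\neq0$;
- **(c)** a vector $z$ with $z^\top Mz<\delta\|z\|^2$.

The proof is in Appendix B. In cases (a) and (b), an update of rank $k$ lowers the Byrd–Nocedal measure $\langle S,L^\top L\rangle-\ln\det(L^\top L)$ by $\Omega(k)$. In case (c), we obtain a cutting plane.

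### 3.2 Homogeneous Feasibility

One step in $y$ can change $S$ in every direction, so we cannot afford to approximate each new $S$ from scratch. Instead, we tie $y$ to the inverse approximation, so that all updates decrease a single function.

The state consists of a matrix $Y$ with $Y^\circ=L^\top L$, a list $B_1,\dots,B_r\succeq0$ of matrices of rank at most $k$, and a vector $y$. We write

$$a_i=\mathcal A(B_i),\qquad Q=I+\frac1w\sum_{i=1}^ra_ia_i^\top,\qquad c_i=1-\frac{a_i^\top y}w,\qquad X=Y+\sum_{i=1}^rc_iB_i,$$

and we maintain the invariants

$$Qy=\mathcal A(Y)+\sum_{i=1}^ra_i,\qquad|a_i^\top y|\le w\ \ (i\le r),\qquad Y\succeq0,\qquad Y^\circ\succ\rho I.\tag{5}$$

They imply $c_i\in[0,2]$, $X\succeq Y$ and $\mathcal A(X)=y$. Our measure of progress is

$$\Phi=\tfrac12y^\top Qy-\ln\det Y^\circ-3kr.$$

The list acts as a buffer. Its coefficients $c_i$ adjust when $Y$ changes, so replacing $Y$ by $Y+D$ moves $y$ only by $Q^{-1}\mathcal A(D)$. The resulting change in $\Phi$ is

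$$\Delta(D)+\tfrac12\mathcal A(D)^\top Q^{-1}\mathcal A(D),\qquad\text{where}\quad\Delta(D)=y^\top\mathcal A(D)-\ln\frac{\det(Y^\circ+D^\circ)}{\det Y^\circ}.\tag{6}$$

The term $\Delta(D)$ is the change in the Byrd–Nocedal measure with $S$ held fixed. Algorithm 1 finds a direction that controls it.

> **Algorithm 1: Scaled random direction**
>
> 1. Call the cut oracle at $y$. If it returns a cut, let $u$ be the new coordinate vector and go to line 5.
> 2. Draw a fresh $\Omega$. Compute $\mathcal V$ from Lemma 4 with $M=LSL^\top$ and $\delta=\Lambda^{-5}$.
> 3. If $\mathcal V$ contains a subspace of type (a) or (b), let $Z$ be an orthonormal basis of it and set $\bar\eta=1/4$. For type (a), set $U=L^\top Z$ and $s=1$. For type (b), set $U=(L^\top-\rho L^{-1})Z$ and $s=-1$. Put $B_0=UU^\top$ and go to line 6.
> 4. If $\mathcal V$ contains a vector $z$ of type (c), set $u=L^\top z/\|L^\top z\|$. Otherwise form $S$ explicitly. If $S\succ0$, stop with outcome (D). If not, take a unit vector $u$ with $u^\top Su\le0$.
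> 5. Set $B_0=uu^\top$, $s=1$ and $\bar\eta=\Lambda$.
> 6. Set $\tau=y^\top\mathcal A(B_0)$, $\eta=\min\{\bar\eta,k/|\tau|\}$ and $B=\eta B_0$. Return $D=sB$.

Here $k/0=\infty$. The small correction $\rho L^{-1}$ in line 3 keeps $Y^\circ$ above $\rho I$.

**Lemma 5.** Suppose (5) holds, $\operatorname{tr}Y<\Lambda$ and $\|y\|\le\sqrt\Lambda$. Then any direction $D=\pm B$ returned by Algorithm 1 has the following properties.

1. We have $B\succeq0$, $\operatorname{rank}B\le k$, $\operatorname{tr}B\le\Lambda$ and $|y^\top\mathcal A(B)|\le k$.
2. If $D=-B$, then $B$ is supported on the leading block and $B^\circ\preceq\frac14(Y^\circ-\rho I)$.
3. Either $\Delta(D)\le-k/12$, or $D$ is *terminal*, meaning that $D=B$, $\operatorname{tr}B=\Lambda$ and $\Delta(D)\le k$.

Algorithm 2 moves along $D$ until the second term of (6) becomes too large or some $c_i$ reaches $0$ or $2$. In the first case it stores the direction. In the second it removes $B_i$ from the list.

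> **Algorithm 2: Random quasi-Newton method for homogeneous feasibility**
>
> Initialize $Y=L=I$, $y=\mathcal A(I)$ and an empty list. While $\operatorname{tr}Y<\Lambda$, repeat:
>
> 1. Obtain $D=\pm B$ from Algorithm 1, or stop with outcome (D). Put $a=\mathcal A(D)$ and $h=Q^{-1}a$.
> 2. Let $\theta$ be the largest number in $[0,1]$ such that $\theta^2a^\top h\le k/12$ and $|a_i^\top(y+\theta h)|\le w$ for all $i$.
> 3. Set $Y\leftarrow Y+\theta D$ and $y\leftarrow y+\theta h$.
> 4. If $\theta<1$, do one of the following, using the new $y$.
>    - *Release.* If $|a_i^\top y|=w$ for some $i$, choose one such $i$, set $Y\leftarrow Y+c_iB_i$, and delete $B_i$ from the list.
>    - *Store.* Otherwise put $B'=\theta B/2$ and $c'=1-y^\top\mathcal A(B')/w$. Set $Y\leftarrow Y-c'B'$ and append $B'$ to the list.
> 5. Update $L$, $L^{-1}$ and $Q^{-1}$.
>
> On leaving the loop, return $X/\operatorname{tr}X$ as outcome (P).

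Every iteration makes progress, and the list stays short.

**Lemma 6.** Suppose an iteration starts from (5) and its direction has the properties in Lemma 5. Then (5) is preserved. Moreover, $\Phi$ decreases by at least $k/24$, unless $\theta=1$ and $D$ is terminal. In that case $\Phi$ increases by at most $25k/24$ and the loop ends.

**Lemma 7.** As long as all directions have the properties in Lemma 5, we have $r\le\bar r:=1500\,m\ln\Lambda$.

These lemmas give our rate for the homogeneous problem. The proofs of Lemmas 5–7 and Theorem 8 are in Appendix C.

**Theorem 8.** Algorithm 2 always solves the problem of Definition 2, using $O(m\ell)$ iterations and cut oracle calls. In expectation, it uses $O((m+n)\ell^2)$ products and $O((m^3+n^3)\ell^2)$ further operations.

If the matrices are given explicitly, the products can be replaced by $O(m\ell\cdot\mathrm{nnz})$ operations. With fast matrix multiplication, the further operations number $O^*(m^3+m\,\mathsf M(n,k))$.

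### 3.3 General Programs

Bisection on the objective value turns Theorem 8 into an SDP solver. Both results of this subsection are proved in Appendix D.

**Theorem 9.** There is a randomized algorithm that always returns an $\epsilon$-solution of (1). In expectation, it uses $O((m+n)\ell^3)$ products and $O((m^3+n^3)\ell^3)$ further operations. On explicit input, its expected number of operations is
$$\tilde O(m\cdot\mathrm{nnz}+m^3+n^3)$$
with classical multiplication, and $O^*(m\cdot\mathrm{nnz}+m^3+m\,\mathsf M(n,k))$ with fast multiplication.

The cut oracle lets us add a convex constraint for which no barrier is available. A *separation oracle* for a convex set $K$, called at $z$, either confirms that $z\in K$ or returns a unit vector $h$ with $h^\top z'\ge h^\top z$ for all $z'\in K$.

**Corollary 10.** Let $K$ be a convex subset of the unit ball of $\mathbb R^m$ with a separation oracle, and let $\|C\|_F,\|A_j\|_F\le1$. Suppose $K$ contains a ball of radius $\epsilon$ whose center $\bar z$ satisfies $C-\mathcal A^*(\bar z)\succeq\epsilon I$. Then we can find $z\in K$ with $C-\mathcal A^*(z)\succ0$ using $O(m\ell)$ separation calls, within the product and operation bounds of Theorem 8.

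## 4. Lower Bound for Randomized Methods

The number of products in Theorem 9 is optimal up to logarithmic factors, even if no dual solution is required. The proof is in Appendix E.

**Theorem 11.** Let $2\le m\le\binom{n-1}2$ and $\epsilon=10^{-10}(m+n)^{-7}$. Suppose a randomized algorithm accesses $C$ and $\mathcal A$ through at most $T$ products. Suppose also that on every instance of (1), with probability at least $2/3$, it returns $X\succeq0$ with
$$\operatorname{tr}X\le1,\qquad\|\mathcal A(X)-b\|_\infty\le\epsilon,\qquad\langle C,X\rangle\le\mathrm{OPT}+\epsilon.$$
Then $T>\max\{m,n-1\}/100$.

By Markov's inequality, the bound $\Omega(m+n)$ also holds for the expected number of products of an algorithm that is always correct.

## 5. Discussion and Comparison

**Products.** For $m=n$, Theorems 9 and 11 show that the complexity is $\tilde\Theta(n)$, while earlier methods need order $n^2$. Solving the whole program thus takes about as many products as one accurate eigenvalue computation.

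**Classical multiplication.** Take $m=n$ and $\mathrm{nnz}=O(n^2)$. The bounds in Table 1 are $n^4$ for the cutting plane method, at least $n^{3.5}$ for the interior point method, and $n^3$ for ours.

**Fast multiplication.** We use $\omega\le9/4$ (OpenAI, 2026) and the bounds of Uznański (2026):
$$\mathsf M(n,n^\beta)\le n^{2+o(1)}\ \ (\beta\le\tfrac12),\qquad\mathsf M(n,n^\beta)\le n^{1+\beta+1/(4\beta)+o(1)}\ \ (\beta\ge\tfrac12).$$
Let $m=n^\alpha$ with $\alpha\le1$, and let $\mathrm{nnz}=O(n^2)$. Our running time has exponent $2+\frac1{4(1-\alpha)}$ for $\alpha\le\frac12$ and $2+\alpha$ for $\alpha\ge\frac12$. This is below the exponents of all the bounds in Table 2 for $0.212\le\alpha\le1$.

| Bound | $m=n^{1/3}$ | $m=n^{1/2}$ | $m=n$ |
|---|---|---|---|
| $m(\mathrm{nnz}+m^2+n^\omega)$ (Lee et al., 2015) | 2.584 | 2.75 | 3.25 |
| $\sqrt n(mn^2+m^\omega+n^\omega)$ (Jiang et al., 2020a) | 2.834 | 3 | 3.5 |
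| $\mathsf M(n,mn)$, one step of the preceding method | 2.521 | 2.667 | 3.125 |
| $m^{3/2}n^2+n^\omega$ (Song and Zhang, 2026) | 2.5 | 2.75 | 3.5 |
| Theorem 9 | **2.375** | **2.5** | **3** |

*Table 2: Exponents of $n$ when $\mathrm{nnz}=O(n^2)$. Jiang et al. (2020a) have a sharper analysis for sparse input, so we also list the cost of the dense product that forms all matrices $S^{-1/2}A_jS^{-1/2}$ once.*

In the setting of Corollary 10, these interior point methods do not apply. There we replace the term $mn^\omega$ of the cutting plane method by $m\,\mathsf M(n,k)$.

**Limitations.** With fast multiplication, interior point methods remain faster on dense input. They are also faster on special problems such as the max-cut relaxation, where $O^*(n^{\omega+1/2})$ operations suffice. We therefore do not obtain the bound $mn^2+m^\omega+n^\omega$ that Huang et al. (2022) ask for in general. Our analysis assumes exact arithmetic, and we report no experiments.

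## 6. Conclusion

We have shown that the matrix-vector complexity of high-accuracy semidefinite programming is $\tilde\Theta(m+n)$. The algorithm treats a quasi-Newton approximation of the inverse slack matrix as part of the primal solution, so that every scaled random update advances the optimization. This removes the factorization from each iteration and gives a cubic running time on sparse input. It would be interesting to know whether deterministic methods can match these bounds.

## Appendix A. Auxiliary Results

We use one cited algorithmic fact. Given a symmetric $p\times p$ matrix $H$, one can compute an invertible $F$ with $F^\top HF$ diagonal in $O(p^3)$ operations, or in $p^{\omega+o(1)}$ operations with fast multiplication. This follows from the factorization $LDL^\top$, with symmetric pivoting and diagonal blocks of order at most two, of Dumas and Pernet (2018). The same bounds hold for Cholesky factorization and inversion.

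**Lemma 12.** If $G$ is a $p\times p$ standard Gaussian matrix and $s>0$, then $\mathbb P(\|G^{-1}\|>\sqrt p/s)\le ps$.

*Proof.* The norm of row $i$ of $G^{-1}$ is the reciprocal of the distance from column $i$ of $G$ to the span of the other columns. This distance is distributed as $|N(0,1)|$, so it is below $s$ with probability at most $s$. Take a union bound and use $\|G^{-1}\|\le\|G^{-1}\|_F$. ∎

**Proof of Proposition 3.** Put $P=L^{-\top}U$. Compute the Cholesky factorization $P^\top P=R^\top R$, and set $Z=PR^{-1}$, which has orthonormal columns. The matrix $I\pm PP^\top=I\pm ZRR^\top Z^\top$ is positive definite, so we can factor $I\pm RR^\top=H^\top H$. Let
$$F=I+Z(H-I)Z^\top,\qquad\text{so that}\qquad F^{-1}=I+Z(H^{-1}-I)Z^\top.$$
Then $F^\top F=I\pm PP^\top$. Hence $L_+=FL$ and $L_+^{-1}=L^{-1}F^{-1}$ are as required. Every multiplication has a dimension at most $k$, and every factorization has order at most $k$. ∎

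## Appendix B. Missing Proof for a Fixed Matrix

**Proof of Lemma 4.** Put $p=2k$. Order the eigenvalues of $E$ so that $|e_1|\ge\dots\ge|e_n|$, with orthonormal eigenvectors $\xi_1,\dots,\xi_n$. The matrix $\Omega_1=[\xi_1,\dots,\xi_p]^\top\Omega$ is standard Gaussian.

By Markov's inequality, $\|\Omega\|^2\le2n^3$ except with probability $1/(2n)$. By Lemma 12 with $s=1/(2np)$, we have $\|\Omega_1^{-1}\|\le2n^{5/2}$ except with probability $1/(2n)$. We may therefore assume that $\|\Omega\|\,\|\Omega_1^{-1}\|\le\Gamma$.

*Case 1: $|e_p|\ge3/4$.* For $x=\Omega c$ with $c\ne0$, we have
$$\|E^qx\|\ge(3/4)^q\|\Omega_1c\|\ge(3/4)^q\|x\|/\Gamma>0 .$$
Thus $\mathcal V_0=\operatorname{range}(E^q\Omega)$ has dimension $p$. By the Cauchy–Schwarz inequality, the ratios $\|E^{j+1}x\|/\|E^jx\|$ are nondecreasing in $j$. Since $q\ge4\ln\Gamma$, it follows that
$$\frac{\|E^{q+1}x\|}{\|E^qx\|}\ge\Big(\frac{\|E^qx\|}{\|x\|}\Big)^{1/q}\ge\tfrac34e^{-1/4}>\tfrac12 .$$

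Let $\Pi$ be the orthogonal projector onto $\mathcal V$. For $v\in\mathcal V_0$, both $v$ and $Ev$ lie in $\mathcal V$. Hence $\|\Pi E\Pi v\|=\|Ev\|>\frac12\|v\|$ for all nonzero $v\in\mathcal V_0$. By the min-max principle, $\Pi E\Pi$ has at least $2k$ eigenvalues of absolute value greater than $1/2$. At least $k$ of them have the same sign, and their eigenvectors span a subspace of type (a) or (b).

*Case 2: $|e_p|<3/4$.* Since $M$ is not positive definite, some $e_j\le-1$, and necessarily $j<p$. Choose $c$ so that $\Omega_1c$ is the $j$th coordinate vector. Then
$$z=e_j^{-q}E^q\Omega c=\xi_j+v,\qquad v\in\operatorname{span}(\xi_{p+1},\dots,\xi_n),\qquad\|v\|\le(3/4)^q\Gamma.$$
We have $z\in\mathcal V$ and $\|z\|\ge1$. Moreover,
$$z^\top Mz=(1+e_j)+v^\top Mv\le\tfrac74\Gamma^2(9/16)^q\le\tfrac74\Gamma^2e^{-q/2}<\delta .$$
So $z$ has type (c). ∎

## Appendix C. Missing Proofs for Homogeneous Feasibility

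### C.1 Proof of Lemma 5

In every case, $B\succeq0$ has rank at most $k$, and $|y^\top\mathcal A(B)|=\eta|\tau|\le k$. We check the remaining claims for each kind of direction.

*Type (a).* Here $B_0\preceq Y^\circ$, so $\operatorname{tr}B\le\Lambda$. Also $\tau=\operatorname{tr}(Z^\top MZ)\le k/2$ and $\Delta(D)=\eta\tau-k\ln(1+\eta)$. If $\eta=1/4$, then
$$\Delta(D)\le k\big(\tfrac18-\ln\tfrac54\big)\le-k/12.$$
Otherwise $|\tau|>4k$. Then $\tau<0$ and $\Delta(D)\le\eta\tau=-k$.

*Type (b).* Since $U=(Y^\circ-\rho I)L^{-1}Z$, we have
$$B_0\preceq(Y^\circ-\rho I)(Y^\circ)^{-1}(Y^\circ-\rho I)\preceq Y^\circ-\rho I .$$
This gives property 2 and $\operatorname{tr}B\le\Lambda$. It also gives $\Delta(D)\le-\eta\tau+k\ln\frac43$, because $B$ has rank at most $k$ and $B^\circ\preceq Y^\circ/4$.

By (3) and the hypotheses, $\|S\|\le\sqrt\Lambda$, $\|L\|\le\sqrt\Lambda$ and $\|L^{-1}\|\le\rho^{-1/2}$. Each column $u=L^\top z-\rho L^{-1}z$ of $U$ therefore satisfies
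$$u^\top Su\ge z^\top Mz-2\sqrt\rho\,\Lambda-\rho\sqrt\Lambda\ge\tfrac32-\tfrac3\Lambda\ge1.49 .$$
Thus $\tau\ge1.49k$ and $\eta\tau\ge0.3725k$. Since $\ln\frac43<0.288$, we obtain $\Delta(D)\le-k/12$.

*Directions from line 5.* We claim that $\tau\le1/\Lambda$. For an oracle cut, or a vector found from the explicit matrix $S$, we have $\tau\le0$. For a vector of type (c), the bound $\|L^\top z\|^2\ge\rho\|z\|^2$ gives $\tau\le\delta/\rho=1/\Lambda$.

Now $\operatorname{tr}B=\eta\le\Lambda$ and $\Delta(D)\le\eta\tau$. If $\eta=\Lambda$, then $\Delta(D)\le1\le k$ and $D$ is terminal. Otherwise $|\tau|>k/\Lambda$, which forces $\tau<0$ and $\Delta(D)\le-k$. ∎

### C.2 Proof of Lemma 6

*The move in line 3.* The equation in (5) is preserved because $Qh=\mathcal A(D)$. The bounds $|a_i^\top y|\le w$ are preserved by the choice of $\theta$.

The function $\theta\mapsto\Delta(\theta D)$ is convex and vanishes at zero. By (6), the move changes $\Phi$ by at most $\theta\Delta(D)+k/24$. This is always at most $25k/24$. It is at most $-k/24$ if $\theta=1$ and $D$ is not terminal. If $\theta=1$ and $D$ is terminal, then $\operatorname{tr}Y\ge\Lambda$ after the move, and the loop ends.

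It remains to treat $\theta<1$. In the next two paragraphs, $Y$ and $y$ denote the values after line 3.

*Release.* The new matrix $Q-a_ia_i^\top/w$ maps $y$ to
$$\mathcal A(Y)+\sum_ja_j-\frac{a_i^\top y}wa_i=\mathcal A(Y+c_iB_i)+\sum_{j\ne i}a_j .$$
So the equation in (5) is preserved. The term $\frac12y^\top Qy$ falls by $w/2=5k$. The determinant of $Y^\circ$ does not decrease, since $c_i\ge0$. The term $-3kr$ rises by $3k$. Over the whole iteration, $\Phi$ changes by at most $25k/24-5k+3k<-k/24$.

*Store.* Here the maximality of $\theta$ forces $\theta^2a^\top h=k/12$. Put $a'=\mathcal A(B')=\pm\theta a/2$. Then
$$a'^\top Q^{-1}a'=\frac k{48},\qquad|a'^\top y|\le\frac12\Big(k+\frac k{12}\Big)\le k.\tag{7}$$
Thus $|a'^\top y|\le w$ and $0\le c'\le1.1$. The new matrix $Q+a'a'^\top/w$ maps $y$ to
$$\mathcal A(Y)+\sum_ja_j+(1-c')a'=\mathcal A(Y-c'B')+\sum_ja_j+a',$$
so the equation in (5) is preserved. The term $\frac12y^\top Qy$ rises by at most $k^2/(2w)=k/20$.

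We also have $\theta B^\circ\preceq Y^\circ$. This is immediate if $D=B$, and it follows from property 2 if $D=-B$. Hence $c'B'^\circ\preceq0.55\,Y^\circ$, and $-\ln\det Y^\circ$ rises by at most $k\ln(1/0.45)<0.8k$. Over the whole iteration, $\Phi$ changes by at most
$$\tfrac{25}{24}k+\tfrac1{20}k+0.8k-3k<-k .$$

*Positivity.* A store subtracts at most $0.55\,\theta B$, and a release only adds to $Y$. So if $D=B$, the iteration does not decrease $Y$ in the semidefinite order. If $D=-B$, it subtracts at most $2B$. By property 2, at least half of $Y^\circ-\rho I$ then remains, and the extra diagonal entries do not decrease. ∎

### C.3 Proof of Lemma 7

Order the current list by time of storage, and put $Q_i=I+w^{-1}\sum_{j<i}a_ja_j^\top$. When $B_i$ was stored, all of $B_1,\dots,B_{i-1}$ were already in the list. The matrix $Q$ at that time therefore dominated $Q_i$, and (7) gives $a_i^\top Q_i^{-1}a_i\ge k/48$. Consequently,
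$$\det Q=\prod_{i=1}^r\Big(1+\frac{a_i^\top Q_i^{-1}a_i}w\Big)\ge\Big(1+\frac1{480}\Big)^r\ge e^{r/481}.$$

On the other hand, (3) gives $\|a_i\|\le\operatorname{tr}B_i\le\Lambda/2$. If $r\le\Lambda$, then $\det Q\le(1+r\Lambda^2/40)^m\le\Lambda^{3m}$, and so $r\le1443\,m\ln\Lambda\le\bar r$.

Finally, (4) gives $\bar r\le0.03\Lambda\le\Lambda-1$. Since $r$ grows by at most one per iteration, the condition $r\le\Lambda$ holds by induction. ∎

### C.4 Proof of Theorem 8

*Correctness.* Initially (5) holds and $\|y\|^2\le n$, so $\Phi\le n/2$. Suppose all directions so far have the properties in Lemma 5. Then Lemma 6 gives (5) and $\Phi\le n/2+25k/24\le2n$.

An iteration starts with $\operatorname{tr}Y<\Lambda$. It adds at most $\Lambda$ to the trace in line 3 and at most $\Lambda$ in a release. Thus $\operatorname{tr}Y\le3\Lambda$. By Lemma 7 and $k\le n/2$,
$$\tfrac12\|y\|^2\le\Phi+3kr+\ln\det Y^\circ\le2n+3k\bar r+n\ln(3\Lambda)\le2300\,mn\ln\Lambda .$$
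Substituting $mn=\epsilon\sqrt\Lambda/10^3$ and $\ln\Lambda\le\sqrt\Lambda/50$ gives $\|y\|^2\le\epsilon\Lambda$. In particular, Lemma 5 applies to the next direction. By induction, all these bounds hold throughout.

Outcome (D) is verified before it is returned. If the loop ends, then $X\succeq0$ and $\operatorname{tr}X\ge\operatorname{tr}Y\ge\Lambda$. Also $\|\mathcal A(X)\|=\|y\|\le\sqrt{\epsilon\Lambda}\le\epsilon\Lambda$. Hence $X/\operatorname{tr}X$ is a valid outcome (P).

*Iterations.* We always have $\Phi\ge-n\ln(3\Lambda)-3k\bar r$. Every iteration except the last lowers $\Phi$ by at least $k/24$. The number of iterations is thus $O((m+n/k)\ln\Lambda)=O(m\ell)$, and each calls the cut oracle once.

*Products.* Initialization takes $n$ products. Let $V=[E^q\Omega,\ E^{q+1}\Omega]$, where $q=O(\ell)$. Computing $V$ and $MV$ takes $O(k\ell)$ products, and computing $\mathcal A(B_0)$ takes at most $k$.

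Forming $S$ explicitly takes $n$ products. If $S\succ0$, this ends the run. Otherwise $M$ is not positive definite, and by Lemma 4 the step has conditional probability at most $1/n$ in each iteration. The expected total is therefore $O(mk\ell^2+n)=O((m+n)\ell^2)$.

*Operations.* To test for types (a), (b) and (c), we diagonalize by congruence the matrices
$$V^\top(\tfrac12I-M)V,\qquad V^\top(M-\tfrac32I)V,\qquad V^\top(\delta I-M)V,$$
which have order $4k$. The required subspace exists exactly when the corresponding diagonal matrix has at least $k$, $k$ or $1$ positive entries, respectively. The map $V$ is injective on the span of the associated columns, so a Cholesky factorization gives an orthonormal basis.

Applying $L$ and $L^\top$ to blocks costs $O(n^2k\ell)$ per iteration. The list is stored in factored form, and Proposition 3 is used at most twice per iteration. Computing $h$ and $\theta$, and updating $Q^{-1}$ by the Sherman–Morrison formula, costs $O(m^2+m\bar r)=O(m^2\ell)$.

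Diagonalizing an explicit $S$ costs $O(n^3)$. This contributes $O(n^2)$ per iteration in expectation, apart from one final use. Forming the output $X$ costs $O(\bar rn^2k)$. Since $mn^2k=O(mn^2+n^3)=O(m^3+n^3)$, the expected total is $O((m^3+n^3)\ell^2)$.

For explicit input, we form $S$ and $B_0$ once per iteration as dense matrices. The data are then read twice per iteration, at cost $O(\mathrm{nnz})$, and the other work fits in the bounds above.

With fast multiplication, each term $n^2k$ becomes $O^*(\mathsf M(n,k))$. The final diagonalization costs $O^*(n^\omega)$. This is $O^*(m\,\mathsf M(n,k))$, because a square product splits into at most $4m$ products of width $k$. ∎

## Appendix D. Missing Proofs for General Programs

### D.1 Proof of Theorem 9

Feasibility implies $|b_j|\le1$ and $|\mathrm{OPT}|\le1$. For $v\in[-1,1]$, define matrices of order $n+2$ by
$$\hat A_0=\operatorname{diag}(C-vI,\,-v,\,1),\qquad\hat A_j=\operatorname{diag}(A_j-b_jI,\,-b_j,\,0)\quad(1\le j\le m).$$
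Each has Frobenius norm at most $3\sqrt{n+2}$. Divide them by $\gamma=3\sqrt{(m+1)(n+2)}$. Apply Theorem 8 with accuracy $\epsilon/(8\gamma)$ and an oracle that always accepts. A product for these matrices costs $O(1)$ products (2) and $O(m+n)$ operations.

*Outcome (P).* Let $X'$ be the leading $n\times n$ block of the output. Let $\sigma,\sigma'\ge0$ be its last two diagonal entries, and put $t=\operatorname{tr}X'+\sigma=1-\sigma'$. Then
$$|\langle A_j,X'\rangle-b_jt|\le\epsilon/8,\qquad|\langle C,X'\rangle-vt+\sigma'|\le\epsilon/8 .$$
The second inequality gives $1-t\le2t+\epsilon/8$, so $t\ge1/4$. Hence $X=X'/t$ satisfies
$$X\succeq0,\qquad\operatorname{tr}X\le1,\qquad\|\mathcal A(X)-b\|_\infty\le\epsilon/2,\qquad\langle C,X\rangle\le v+\epsilon/2 .$$

*Outcome (D).* The last diagonal entry gives $y_0>0$. Put $z=-(y_1,\dots,y_m)/y_0$. The other two blocks give $C-\mathcal A^*(z)\succ(v-b^\top z)I$ and $b^\top z>v$. Hence $\phi(z)>v$.

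At $v=1$, outcome (D) is impossible, so we obtain a matrix $X$. Also $\phi(0)\ge-1$. Starting from $[v_-,v_+]=[-1,1]$, bisection maintains a pair $(X,z)$ with $\phi(z)\ge v_-$ and $\langle C,X\rangle\le v_++\epsilon/2$. After $O(\ell)$ calls we have $v_+-v_-\le\epsilon/2$, and the pair is an $\epsilon$-solution. The costs are those of Theorem 8 multiplied by $O(\ell)$. ∎

### D.2 Proof of Corollary 10

Use the matrices $C,-A_1,\dots,-A_m$, divided by $\sqrt{m+1}$, and write $y=(t,z)$. Define the cut oracle as follows.

- If $t\le0$, return $g=(1,0)$.
- If $t>0$, call the separation oracle at $z/t$, and accept if $z/t\in K$.
- If that call returns $h$, put $\beta=\max\{h^\top z/t,-1\}$ and return $g=(-\beta,h)/\sqrt2$.

In the last case, $\bar z-\epsilon h\in K$ gives $\beta\le h^\top\bar z-\epsilon\le1$. So every returned cut satisfies $\|g\|\le1$ and $g^\top y\le0$. With $\bar y=(1,\bar z)$, it also satisfies $g^\top\bar y\ge\epsilon/\sqrt2$.

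The scaled matrix at $\bar y$ dominates $\epsilon I/\sqrt{m+1}$. Thus every combination of the form in outcome (P) has inner product at least $\epsilon/\sqrt{m+1}$ with $\bar y$. Since $\|\bar y\|\le\sqrt2$, outcome (P) is impossible at accuracy $\epsilon/(2\sqrt{m+1})$. Theorem 8 therefore returns outcome (D), and $z/t$ is the required point. ∎

## Appendix E. Missing Proof of the Lower Bound

Let $\mathcal W(d,\nu)$ be the law of $GG^\top$ for a $d\times\nu$ standard Gaussian matrix $G$.

**Lemma 13.** Suppose a randomized algorithm makes $T\le d/100$ adaptive queries $v\mapsto Wv$. Its output distributions under $W\sim\mathcal W(d,d)$ and $W\sim\mathcal W(d,d-1)$ have total variation distance at most $0.11$.

*Proof.* We may assume that the queries are orthonormal. We use the Bartlett decomposition. The first column of a $\mathcal W(d,\nu)$ matrix is $(s,\sqrt s\,g)$, with $s\sim\chi^2_\nu$ and $g$ standard Gaussian. The Schur complement of its first entry has law $\mathcal W(d-1,\nu-1)$, and these three objects are independent.

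Apply this inductively, rotating each new query to the first unused coordinate. After $t$ queries, $W$ is the sum of a known matrix and a matrix on the orthogonal complement of the queries. The latter has law $\mathcal W(d-t,\nu-t)$ and is independent of the history.

The output is therefore a function, not depending on $\nu$, of the algorithm's own randomness, of Gaussian vectors, and of variables $s_t\sim\chi^2_{\nu-t}$ for $0\le t<T$. All of these are independent.

The likelihood ratio of $\chi^2_{j+1}$ to $\chi^2_j$ is $\sqrt s/\mathbb E\sqrt s$, with $s\sim\chi_j^2$. Hölder's inequality gives
$$(\mathbb E\sqrt s)^2\ge\frac{(\mathbb Es)^3}{\mathbb Es^2}=\frac{j^2}{j+2}.$$
So the ratio has second moment at most $1+2/j$. Here $j\ge d/2$, and the total variation distance is at most
$$\tfrac12\sqrt{(1+4/d)^T-1}\le\tfrac12\sqrt{e^{0.04}-1}<0.11 .\qquad∎$$

**Proof of Theorem 11.** We give one construction with $d=n-1$ and one with $d=m$. In both, $W$ has one of the two laws in Lemma 13. Put $\bar W=W/(200d^2)$ and $\mu=5\cdot10^{-7}d^{-5}$. We use three events.

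- Under either law, Markov's inequality for $\operatorname{tr}W$ gives $\|\bar W\|_F\le1/2$ with probability at least $0.99$.
- Under $\mathcal W(d,d)$, Lemma 12 with $s=1/(100d)$ gives $\lambda_{\min}(\bar W)\ge\mu$ with probability at least $0.99$.
- Under $\mathcal W(d,d-1)$, a unit null vector $\xi$ is distributed, up to sign, as $g/\|g\|$ for a standard Gaussian vector $g$. Hence $|\xi_1|\ge10^{-3}d^{-1/2}$ with probability at least $0.98$.

Assume that the relevant events hold, and write $t=X_{nn}$ for the last diagonal entry of a correct output.

*Construction 1: $d=n-1$.* Take
$$C=\operatorname{diag}(0,1),\qquad A_1=\operatorname{diag}(I_d/d,0),\quad b_1=\tfrac1{2d},\qquad A_2=\operatorname{diag}(\bar W,-\tfrac12),\quad b_2=0,$$
and let all other constraints be zero. For every unit vector $v$, the matrix $\operatorname{diag}(\frac12vv^\top,v^\top\bar Wv)$ is feasible.

If $W$ is singular, then $\mathrm{OPT}=0$ and $t\le\epsilon$. If $W$ is nonsingular, the leading block of the output has trace at least $\frac12-d\epsilon\ge\frac14$. The second constraint then gives $t\ge\mu/2-2\epsilon>\epsilon$.

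*Construction 2: $d=m$.* Choose $m$ positions above the diagonal of the leading $(n-1)\times(n-1)$ block. Let $x(X)\in\mathbb R^m$ collect the entries of $X$ at these positions. Minimize $-X_{nn}$ subject to
$$\bar Wx(X)-\tfrac12X_{nn}\mathbf e_1=0,$$
where $\mathbf e_1$ is the first coordinate vector. The constraint matrices have Frobenius norm at most one, and $X=0$ is feasible.

If $W$ is singular, the inner product of the residual with $\xi$ gives $t|\xi_1|/2\le\sqrt d\,\epsilon$. Hence $t\le2000d\epsilon$.

If $W$ is nonsingular, put $x=\frac\mu{2n}\bar W^{-1}\mathbf e_1$, so that $\|x\|\le1/(2n)$. Place $x$ symmetrically at the chosen positions, put $1/n$ on the diagonal of the leading block, and set $X_{nn}=\mu/n$. This matrix is diagonally shifted by at least the norm of its off-diagonal part, so it is positive semidefinite. It has trace at most one and satisfies the constraints. Hence a correct output has $t\ge\mu/n-\epsilon>2000d\epsilon$.

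In both constructions, each product (2) can be answered with at most one query to $W$, and a threshold on $t$ decides whether $W$ is singular. Under either law, this test is correct with probability at least $\frac23\cdot0.97>0.64$. Its two output distributions therefore have total variation distance greater than $0.28$. By Lemma 13, $T>d/100$ for both values of $d$. ∎
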